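\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Maximal rank for general translates]{Symbolic powers of ideals of general
linear spaces, and maximal rank for general translates of a subscheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hartshorne and Hirschowitz found the Hilbert function of a union of general lines,
and Alexander and Hirschowitz found that of sufficiently many general fat points of
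bounded multiplicity. We prove the corresponding theorem for an arbitrary subscheme
$Z\subset\pr^n$ of dimension $r$, where $1\leq r<n/2$, in characteristic zero:
every union of sufficiently many general translates of $Z$ has maximal rank in all degrees.
This determines the Hilbert function of the $m$-th symbolic power of the ideal of $s$ general
lines in $\pr^3$, or of $s$ general disjoint linear spaces of any fixed dimension,
once $s$ is large in terms of $m$. We give applications to containments of
symbolic powers in ordinary powers.
\end{abstract}

\maketitle

\renewcommand{\thetheorem}{\thesection.\arabic{theorem}}
\setcounter{theorem}{0}

\section{Introduction}

The methods of Bocci and Harbourne \cite{BH} compare the symbolic powers $I^{(m)}$ of a
homogeneous ideal with its ordinary powers by means of two invariants: the least degree
$\alpha(I^{(m)})$ of a nonzero element, and the limit $\gamma(I)=\lim_m\alpha(I^{(m)})/m$.
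Guardo, Harbourne and Van Tuyl \cite{GHV1,GHV2} began to carry these methods over to unions of lines.
Their device of treating lines in $\pr^3$ as points of $\pr^1\times\pr^1$ reaches at most four
general lines. Behind their questions lies a more basic one. What is the Hilbert function of
$I^{(m)}$ when $I$ is the ideal of many general lines, or of many general linear spaces?

We work over an algebraically closed field $\Bbbk$ of characteristic zero, with
$S=\Bbbk[x_0,\ldots,x_n]$ and $G=\operatorname{GL}_{n+1}(\Bbbk)$. A subscheme $X\subset\pr^n$
has Hilbert function $H_X$ and Hilbert polynomial $P_X$. It has \emph{maximal rank} if each map
$S_d\to H^0(\cO_X(d))$ is injective or surjective. A \emph{translate} of $X$ is a scheme $gX$ with $g\in G$.

For points a great deal is known. Alexander and Hirschowitz \cite{AH} proved maximal rank for
sufficiently many general fat points of bounded multiplicity. The recent proofs of Nagata's conjecture and of its
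analogues for many points in higher dimension \cite{OAI} settle the corresponding questions about $\gamma$.

In positive dimension the model result is the theorem of Hartshorne and Hirschowitz \cite{HH} that
general reduced lines in $\pr^n$, $n\geq3$, have maximal rank. Carlini, Catalisano and Geramita \cite{CCG}
conjectured an extension to linear spaces of any dimension, and proved it for lines together with one plane.
Lines together with one multiple line are treated in \cite{Al,BDSSS}. Unions of fat linear spaces are studied in
\cite{DHST}, where a value of $\gamma$ is conjectured. As far as we know, maximal rank for all sufficiently large
unions was open even for double lines in $\pr^3$ and for reduced planes in $\pr^5$.

Our main result shows that the shape of the components does not matter at all. The hypothesis
$r<n/2$ says exactly that general translates are disjoint.

\begin{theorem}\label{main}
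Let $1\leq r<n/2$, and let $Z_1,\ldots,Z_\nu\subset\pr^n$ be closed subschemes of dimension $r$.
There is an integer $d_0$ with the following property. For any $s_1,\ldots,s_\nu\geq0$,
the union $X$ of $s_i$ general translates of $Z_i$, $1\leq i\leq\nu$, satisfies
\[
H_X(d)=\min\Big\{\binom{d+n}{n},\ \sum_i s_iP_{Z_i}(d)\Big\}\qquad\text{for all }d\geq d_0.
\]
If $\sum_is_i$ is sufficiently large, then $X$ has maximal rank.
\end{theorem}

The $Z_i$ may be reducible or nonreduced, and may have embedded components. Put $h=n-r$, and call a linear space of
dimension $r$ a \emph{flat}. In degree $d\geq m-1$ a flat of multiplicity $m$ imposes
\[
c_m(d)=\sum_{i=0}^{m-1}\binom{i+h-1}{h-1}\binom{d-i+r}{r}
\]
conditions.

\begin{corollary}\label{fatCor}
Let $1\leq r<n/2$ and $m\geq1$. There is an $s_0$ such that, for $s\geq s_0$ general flats
$\Lambda_1,\ldots,\Lambda_s$ and any multiplicities $1\leq m_i\leq m$,
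\[
\dim\Big(\bigcap_iI(\Lambda_i)^{m_i}\Big)_d=\max\Big\{0,\ \binom{d+n}{n}-\sum_ic_{m_i}(d)\Big\}
\qquad\text{for all }d\geq m-1.
\]
In particular, if $I$ is the ideal of $s\geq s_0$ general lines in $\pr^3$, then for $d\geq m-1$,
\[
\dim (I^{(m)})_d=\max\Big\{0,\ \binom{d+3}{3}-\frac{s\,m(m+1)(3d+5-2m)}{6}\Big\}.
\]
\end{corollary}

The case $m=1$ proves the conjecture of \cite{CCG} for sufficiently many disjoint linear spaces of the same dimension.
For the problems of \cite{GHV1,GHV2} we obtain the following.

\begin{corollary}\label{containCor}
Let $1\leq r<n/2$, and let $I$ be the ideal of $s$ general flats. Fix $m,q\geq1$ and $\epsilon>0$.
For all sufficiently large $s$:
\begin{itemize}
\item $I^{(m)}\subseteq I^q$ if $\binom{m+h-1}{h}>q^h$;
\item $I^{(m)}\not\subseteq I^q$ if $\binom{m+h-1}{h}<q^h$;
\item the ratio of $\gamma(I)$ to $\big(\binom nr s\big)^{1/h}$ is within $\epsilon$ of $1$.
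\end{itemize}
\end{corollary}

The proofs are completed in Section \ref{proofs}. The threshold $s_0$ depends on $m$, so we do not obtain
the exact value of $\gamma(I)$ conjectured in \cite{DHST}.

We do not use the Horace method. Our starting point is a stationarity argument that goes back to
\AA dlandsvik \cite{Ad} and was developed by Nenashev \cite{Ne} and by Taveira Blomenhofer and Casarotti \cite{BC}.
It gives maximal rank in degree $d$ unless the number of conditions is within $O(d^{2r})$ of $\dim S_d$.
That estimate suffices for Corollary \ref{containCor}. For Theorem \ref{main} the error must be removed completely.
When $n=2r+1$, the error is as large as the effect of changing $d$ by a constant.

We first prove the estimate for a wide class of incomplete linear systems. This lets us set aside some of the
translates and make them collide. The collisions create embedded components that move while the rest of the scheme stays fixed.
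Components of dimensions $r-1,r-2,\ldots,0$ each reduce the error by a factor of $d$. Finally, we construct two collisions that
differ by a single condition, and Rado's theorem on independent transversals removes what is left.
The use of embedded points arising from collisions comes from \cite{HH}. The idea of reserving a flexible part to
absorb an error is borrowed from the absorbing method in combinatorics \cite{RRS}.

\renewcommand{\thetheorem}{\thesubsection.\arabic{theorem}}
\setcounter{theorem}{0}

\section{Background}

\subsection{Conditions imposed by translates}
From now on $r\geq1$ and $h=n-r\geq r+1$. Write $N_d=\binom{d+n}{n}$ and $M_d=\binom{d+r}{r}$.
The letter $Z$ always denotes a subscheme of dimension $r$, and $c=P_Z(d)$.

For a subscheme $X$, let $W_X\subseteq S_d^*$ be the annihilator of $I(X)_d$. Thus $\dim W_Z=c$ for large $d$.
Let $A\subseteq S_d$ be a subspace. The \emph{rank} of $X_1,\ldots,X_s$ on $A$ is the dimension of the image of
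$\sum_iW_{X_i}$ in $A^*$. Equivalently, it is the codimension in $A$ of the forms vanishing on all the $X_i$.
The $X_i$ are \emph{independent on} $A$ if the rank is $\sum_i\dim W_{X_i}$. They \emph{kill} $A$ if the rank is $\dim A$.
Implied constants, and the meaning of ``$d$ large'', may depend on the fixed schemes under discussion.
They never depend on $A$ or on the number of translates.

A \emph{$k$-block} of $Z$ is a point of the closure, in the Hilbert scheme, of the locus of disjoint unions
of $k$ translates of $Z$. Translates and initial degenerations of $k$-blocks are again $k$-blocks.

\begin{remark}\label{semicont}
If $B$ is a $k$-block and $d$ is large, then $W_B$ has dimension $kc$ and is a limit of spaces
$W_{g_1Z}+\cdots+W_{g_kZ}$. Hence the rank of $k_1+\cdots+k_q$ general translates of $Z$ on $A$ is at least the rank of any
collection of blocks of sizes $k_1,\ldots,k_q$. In particular, in proving lower bounds for ranks we may replace $Z$
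by the scheme defined by its generic initial ideal.
\end{remark}

\begin{remark}\label{stationary}
Suppose a subspace $K(\xi_1,\ldots,\xi_s)$ of a fixed vector space depends rationally on parameters in irreducible varieties.
Suppose also that for each $i$ it contains a subspace of the same dimension that does not depend on $\xi_i$.
Then $K$ is constant. This is the form in which we use stationarity.
\end{remark}

\subsection{Strongly stable sets of monomials}
A set of monomials is \emph{strongly stable} if it is closed under replacing a factor $x_j$ by $x_i$ with $i<j$.
We use the following standard facts \cite{Gr2}.
\begin{itemize}
\item Generic initial ideals are strongly stable.
\item For the reverse lexicographic order, their formation commutes with saturation and with restriction to a general hyperplane.
On the monomial side these operations are $J\mapsto J:x_n^\infty$ and setting $x_n=0$.
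\item If $J$ is strongly stable, then $J:x_i^\infty=J:(x_0,\ldots,x_i)^\infty$. This ideal is obtained by setting
$x_i=\cdots=x_n=1$ in the generators of $J$.
\end{itemize}
The \emph{density} of a set of monomials of one degree is its proportion among all monomials of that degree in the given variables.

\begin{lemma}\label{density}
Let $\cU$ be a set of monomials of degree $D$ in $x_0,\ldots,x_l$, with density $\beta$.
\begin{enumerate}
\item[(a)] In each degree at least $D$, the multiples of elements of $\cU$ have density at least $\beta$.
\item[(b)] Suppose $\cU$ is strongly stable, $l\geq1$ and $z\geq1$. Then $\cU$ contains a proportion at least $\beta$
of the monomials of degree $D$ whose $x_l$-exponent is less than $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give the pair $(u,ux_i)$ a weight equal to the $x_i$-exponent of $ux_i$. Each monomial of degree $D$ then has total weight $D+l+1$,
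and each monomial of degree $D+1$ has total weight $D+1$. Double counting proves (a) in degree $D+1$, and hence in general.

For (b), slice $\cU$ according to the exponent $i$ of $x_l$, and regard each slice as a set of monomials in $x_0,\ldots,x_{l-1}$.
Slice $i-1$ contains the multiples of slice $i$. By (a), the densities of the slices are nonincreasing in $i$.
\end{proof}

\begin{lemma}\label{green}
Let $D$ be large. Let $\cU$ be a strongly stable set of monomials of degree $D$ in $x_0,\ldots,x_n$, with density $\theta$.
Let $\beta$ be the density of $\cU\cap\Bbbk[x_0,\ldots,x_r]$ among the monomials in $x_0,\ldots,x_r$. Then
\[
\theta\leq\tfrac12\beta\ \text{ if }\beta\leq\tfrac12,\qquad 1-\theta\geq\tfrac32(1-\beta)\ \text{ if }\beta\geq\tfrac12.
\]
\end{lemma}

\begin{proof}
The span of $\cU$ is invariant under a Borel subgroup, and the flat $x_{r+1}=\cdots=x_n=0$ has a dense orbit under this subgroup.
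So the restriction of the span to a general flat has dimension $\beta M_D$.

Green's hyperplane restriction theorem \cite{Gr1} says that, among subspaces of $S_D$ of a given dimension, the lexicographic segment has the
smallest restriction to a general hyperplane. That restriction is again a lexicographic segment, so the theorem can be iterated.
Hence the lexicographic segment of density $\theta$ has density $\beta'\leq\beta$ among the monomials in $x_0,\ldots,x_r$.

For some $k$, this segment consists of all monomials with $x_0$-exponent greater than $D-k$, together with
$x_0^{D-k}$ times a strongly stable set in $x_1,\ldots,x_n$. Apply Lemma \ref{density}(b) repeatedly to the latter set, with $z=1$.
This gives $\theta\leq\varphi(\beta')\leq\varphi(\beta)$, where $\varphi$ is the piecewise linear function through $(0,0)$ and the points
$(M_k/M_D,N_k/N_D)$, $0\leq k\leq D$.

The slopes of $\varphi$ are proportional to $\binom{k+n-1}{n-1}/\binom{k+r-1}{r-1}$, so $\varphi$ is convex.
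As $D\to\infty$, $\varphi(1/2)$ tends to $2^{-n/r}<1/4$. Both inequalities follow from convexity.
\end{proof}

\subsection{Large linear systems}
Call $A\subseteq S_d$ \emph{$t$-large} if $A\supseteq\mathfrak a_d$ for some ideal $\mathfrak a$ that is generated by forms of degree at most $t$
and whose zero locus has codimension at least $r+1$. The unit ideal is allowed, so $S_d$ is $0$-large.
A subspace containing a $t$-large one is $t$-large. Taking products of ideals shows that the intersection of a
$t$-large and a $t'$-large subspace is $(t+t')$-large.

\begin{lemma}\label{large}
Let $H$ be either $G$ or the stabilizer in $G$ of a line $\ell$. Let $X$ be a subscheme, and suppose $(q+M_t)H_X(t)<N_t$.
Then for general $g_1,\ldots,g_q\in H$ and every $d\geq t$, the space $I(g_1X\cup\cdots\cup g_qX)_d$ is $t$-large.
\end{lemma}

\begin{proof}
Work in degree $t$. Fix a flat $\Lambda$ disjoint from $\ell$, where $\ell$ is any line if $H=G$. Put
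\[
U_s=W_{g_1X}+\cdots+W_{g_sX},\qquad K_s=W_\Lambda\cap U_s.
\]
It suffices to show that $K_q=0$. In that case the forms of degree $t$ vanishing on the $q$ translates restrict onto $H^0(\cO_\Lambda(t))$.
Their zero locus then misses $\Lambda$, and so has codimension at least $r+1$.

Suppose $K_q\neq0$. Since $\dim W_\Lambda=M_t$, we have $\dim K_s=\dim K_{s+1}$ for some $s$ with $q\leq s<q+M_t$.
By Remark \ref{stationary}, $K=K_s$ does not depend on the $g_i$. Translating all the $g_i$ simultaneously shows that
$U_s$ contains the $H$-module generated by $K$. As $\dim U_s<N_t$, the annihilator of this module is a nonzero $H$-submodule of $S_t$.

Every such submodule contains $(I(\ell)^t)_t$. For $H=G$ this holds because $S_t$ is irreducible. For the stabilizer of $\ell$ it holds because
$(I(\ell)^t)_t$ is the space of invariants of the unipotent radical, and is irreducible.
But $(I(\ell)^t)_t$ restricts onto $H^0(\cO_\Lambda(t))$, so no nonzero element of $W_\Lambda$ annihilates it. This is a contradiction.
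\end{proof}

\section{Maximal rank up to an error term}

Fix $\eta_r>0$ with $(1-(r+1)\eta_r)^n>3/4$, and put $\eta_j=2^{j-r}\eta_r$ for $0\leq j\leq r$.
An $\eta_rd$-large space contains all degree $d$ multiples of a nonzero form of degree at most $\eta_rd$.
Its dimension is therefore at least $\frac23N_d$ for large $d$. We prove the following statement by descending induction on $j$.

\smallskip
\noindent$(R_j)$\quad\emph{For every $Z$ of dimension $r$ there is a constant $C$ such that the following holds for large $d$ and every
$\eta_jd$-large $A\subseteq S_d$. A collection of $s$ general translates of $Z$ is independent on $A$ if $sc\leq\dim A-Cd^{r+j}$,
and kills $A$ if $sc\geq\dim A+Cd^{r+j}$.}

\subsection{The first estimate}
For $A=S_d$, the argument of \cite{Ne,BC} rests on the irreducibility of $S_d$. For large linear systems we replace irreducibility
by a semistability property.

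\begin{proposition}\label{semistable}
Let $d$ be large, let $A\subseteq S_d$ be $\eta_rd$-large, and let $A'\subseteq A$ be a subspace.
Then the rank of a general translate of $Z$ on $A'$ is at least $c\dim A'/\dim A$.
\end{proposition}

\begin{proof}
Call $x_{r+1},\ldots,x_n$ the \emph{normal} variables. Write each monomial as $uv$, with $u$ in $x_0,\ldots,x_r$ and $v$ in the normal variables.
Order the monomials of a given degree first by $\deg u$, and then lexicographically.
Let $\cA'\subseteq\cA$ be the sets of initial monomials of $A'$ and $A$ in general coordinates. Both are strongly stable.

Put $t=\lfloor\eta_rd\rfloor$, and let $\mathfrak a$ be an ideal as in the definition of largeness.
Modulo the normal variables, $\mathfrak a$ has no zeros, so it contains every form of degree at least $(r+1)t$. Hence
\begin{equation}\label{inA}
\cA\text{ contains every monomial }uv\text{ of degree }d\text{ with }\deg u\geq(r+1)t.
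\end{equation}

By Remark \ref{semicont}, we may assume that $I(Z)$ is a monomial ideal that is strongly stable for the \emph{reversed} order of the variables.
Its radical is then generated by the normal variables. Let $\cZ$ be the set of the $c$ monomials of degree $d$ outside $I(Z)$,
and let $\delta=|\cA'\cap\cZ|$. By semicontinuity, the rank in question is at least $\delta$. So it suffices to prove
\begin{equation}\label{goal}
|\cA'|/|\cA|\leq\delta/c.
\end{equation}

Choose $z$, independent of $d$, such that $I(Z)$ is generated in degrees at most $z$ and contains $(x_{r+1},\ldots,x_n)^z$.
For a normal monomial $v$ of degree less than $z$, the \emph{layer} of $v$ is the set of all monomials $uv$ of degree $d$.
If no generator $u'v'$ of $I(Z)$ has $v'\mid v$, then the whole layer lies in $\cZ$. This is so for $v=1$.
Otherwise $x_r^zv\in I(Z)$, and the elements of $\cZ$ in the layer have $x_r$-exponent less than $z$.

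Let $\cZ^-$ be the union of the layers of the first kind. Obtain $\cZ^+$ from it by adding, from each of the other layers,
all monomials with $x_r$-exponent less than $z$. Then $\cZ^-\subseteq\cZ\subseteq\cZ^+$, and $|\cZ^\pm|/c\to1$ as $d\to\infty$.

Put $D=d-z$. Let $\cU_0$ be the set of monomials $u$ of degree $D$ in $x_0,\ldots,x_r$ with $ux_n^z\in\cA'$, and let $\beta$ be its density.
By strong stability, in each layer $\cA'$ contains every $uv$ with $u$ a multiple of an element of $\cU_0$. Lemma \ref{density} therefore gives
\begin{equation}\label{delta}
\delta\geq\beta|\cZ^-|,\qquad c-\delta\leq(1-\beta)|\cZ^+|.
\end{equation}

Let $\pi$ be the operation on monomials that replaces each normal variable by $x_r$. The set $\cU=\pi^{-1}(\cU_0)$ is strongly stable,
and its part in $x_0,\ldots,x_r$ is $\cU_0$. So Lemma \ref{green} applies to $\cU$. Note also that $wx_n^z\in\cA'$ implies $w\in\cU$.

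Suppose $\beta\leq1/2$. At most $|\cU|\leq\beta N_D/2$ elements of $\cA'$ are divisible by $x_n^z$.
The others are sent by $\pi$ into $\cA'\cap\cZ$, with fibers of size at most $z(d+1)^{h-1}$.
Now $N_d/c$ has order $d^h$, so \eqref{delta} gives
\[
|\cA'|\leq\big(\tfrac12+o(1)\big)N_d\,\delta/c.
\]
Since $|\cA|\geq\frac23N_d$, this proves \eqref{goal}.

Suppose $\beta\geq1/2$, and put $\mu=D-(r+1)t$. If $w\notin\cU$ has degree $D$ and normal degree at most $\mu$,
then $wx_n^z\in\cA\setminus\cA'$ by \eqref{inA}. The fiber of $\pi$ over a monomial with $x_r$-exponent $a$ has $\binom{a+h}{h}$ elements.
Of these, $\binom{\min(a,\mu)+h}{h}$ have normal degree at most $\mu$. The proportion is at least $(\mu/D)^h\geq3/4$. Thus
\[
|\cA\setminus\cA'|\geq\tfrac34\cdot\tfrac32(1-\beta)N_D\geq\big(\tfrac98-o(1)\big)N_d\,\frac{c-\delta}{c}\geq|\cA|\,\frac{c-\delta}{c},
\]
which is \eqref{goal}.
\end{proof}

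\begin{proposition}\label{base}
Statement $(R_r)$ holds.
\end{proposition}

\begin{proof}
Let $a=\dim A$, and let $W_g$ be the image of $W_{gZ}$ in $A^*$. Proposition \ref{semistable} says that
$\dim W_g=c$ for general $g$. It also says that, for each subspace $U\subseteq A^*$ and general $g$,
\begin{equation}\label{ss}
\dim(U\cap W_g)\leq c\dim U/a.
\end{equation}
Put $U_s=W_{g_1}+\cdots+W_{g_s}$ and $\kappa_s=\dim(W_g\cap U_s)$, with all group elements general.
The sequence $\kappa_s$ is nondecreasing. We claim that $\kappa_s=\kappa_{s+1}=\kappa$ is impossible when $0<\kappa<c$.

If it occurs, then $K(g)=W_g\cap U_s=W_g\cap U_{s+1}$ depends only on $g$, by Remark \ref{stationary}.
Let $U$ be the span of the $K(g)$ for general $g$. Then $U$ lies in the sum of any $s$ general $W_{g_i}$, and $U\cap W_g=K(g)$.
Among $s+2$ general spaces $W_{g_i}$, each meets the sum of the others exactly in $K(g_i)$.
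Their images in $A^*/U$ are therefore independent, each of dimension $c-\kappa$. It follows that
\[
\dim U+s(c-\kappa)=\dim U_s\leq sc,\qquad \dim U+(s+2)(c-\kappa)\leq a.
\]
By \eqref{ss}, $\dim U\geq\kappa a/c$. The first inequality now gives $a\leq sc$, and the second gives $(s+2)c\leq a$. This proves the claim.

Let $s_1$ be the last index with $\kappa_{s_1}=0$. Then $s_1+1$ general translates are independent, so $s_1c<a$.
By the claim, $\kappa_{s_1+c}=c$. Thus $U_{s_1+c}$ contains the general $W_g$, and so equals $A^*$. In particular $(s_1+c)c\geq a$.
Hence $s$ general translates are independent if $sc\leq a-c^2$, and kill $A$ if $sc\geq a+c^2$. Finally, $c^2=O(d^{2r})$.
\end{proof}

\subsection{Reducing the error with embedded components}
We first construct blocks with a movable embedded part of prescribed dimension and large multiplicity.

\begin{lemma}\label{blocks}
Let $0\leq j<r$ and $K>0$, and put $b=j+2$. There exist a $k$-block $B$ of $Z$, a subscheme $B_0\subset B$,
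a connected subgroup $L\subset G$ preserving $B_0$, and elements $\tau_1,\ldots,\tau_b\in L$, such that for large $d$:
\begin{enumerate}
\item[(a)] $y=\dim(W_B/W_{B_0})$ satisfies $y\geq Kkd^j$ and $y=O(d^j)$;
\item[(b)] $W_{\tau_1B}\cap\cdots\cap W_{\tau_bB}=W_{B_0}$;
\item[(c)] $X=\tau_1B\cup\cdots\cup\tau_bB$ has dimension $r$ and degree $k\deg Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a disjoint union of $k$ translates of $Z$, and let $J$ be the reverse lexicographic generic initial ideal of $I(Y)$.
Let $B$ be defined by $J$, and $B_0$ by $J_0=J:x_{n-j-1}^\infty$.
The generators of $J_0$ do not involve the $b$ variables $x_{n-j-1},\ldots,x_n$. Let $L$ be the general linear group in these variables.
Let the $\tau_a$ be the permutations exchanging $x_{n-j-1}$ with each of them in turn, the identity included.

The module $J_0/J$ is annihilated by a power of $(x_0,\ldots,x_{n-j-1})$. This gives $y=O(d^j)$ and (c).
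It also shows that $J_0/\sum_aI(\tau_aB)$ is annihilated by a power of every variable, which gives (b).

It remains to bound $y$ from below. Let $J'$ and $J'_0$ be the ideals of $S'=\Bbbk[x_0,\ldots,x_{n-j}]$ having the same generators as
$J:x_{n-j}^\infty$ and $J_0$ respectively. The Hilbert polynomial of $J'_0/J'$ is a constant $e$, and
$y\geq(1-o(1))\,e\,d^j/j!$.

The ring $S'/J_0'$ has depth at least $2$, so the sheaf of $J'_0$ has no $H^1$ in any twist.
Hence $h^1(\widetilde{J'}(t))\leq e$ for all $t$. Moreover, $J'$ is the generic initial ideal of the saturated ideal of a general section
$Y'=Y\cap\pr^{n-j}$. This section is a disjoint union of $k$ schemes of dimension $r-j\geq1$. By semicontinuity,
\[
e\geq h^1(\cI_{Y'}(t))\geq k\binom{t+r-j}{r-j}-\binom{t+n-j}{n-j}.
\]
Choosing first $t$ and then $k$ large makes $e/k$ as large as we please.
\end{proof}

\begin{proposition}\label{step}
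For $0\leq j<r$, statement $(R_{j+1})$ implies $(R_j)$. Hence $(R_0)$ holds.
\end{proposition}

\begin{proof}
Let $\sigma=Cd^{r+j+1}$, with $C\geq1$, be the error term in $(R_{j+1})$ for $Z$. Let $A$ be $\eta_jd$-large.
Fix $f>0$ with $f\,n!\deg Z<r!\,\eta_j^h/2$. Apply Lemma \ref{blocks} with $K=8bC/f$, and put $q=\lfloor fd^h/k\rfloor$.
Since $h\geq r+1$, for large $d$ we have
\begin{equation}\label{capacity}
qy\geq4b\sigma.
\end{equation}

Choose general $g_1,\ldots,g_q\in G$. By Lemma \ref{blocks}(c) and the choice of $f$, Lemma \ref{large} applies to the $g_iX$ with $t=\lfloor\eta_jd\rfloor$.
So $A\cap I(\bigcup_ig_iX)$ is $\eta_{j+1}d$-large. Also $qP_X(d)\leq\frac12\dim A$, so the $g_iX$ are independent on $A$ by $(R_r)$. Put
\[
A_0=A\cap I\Big(\bigcup_ig_iB_0\Big),\qquad a_0=\dim A_0=\dim A-q(kc-y),\qquad T=A_0^*.
\]
The independence of the $g_iX$ means that the map
\begin{equation}\label{inj}
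\bigoplus_{i=1}^qW_{g_iX}/W_{g_iB_0}\longrightarrow T
\end{equation}
is injective. For $p\in L$, let $Y_i(p)$ be the image in $T$ of $W_{g_ipB}/W_{g_iB_0}$.
It has dimension $y$ when $p=\tau_a$, and hence when $p$ is general.

Let $U_u\subseteq T$ be spanned by the conditions imposed by $u$ further general translates of $Z$.
Since $A_0$ is $\eta_{j+1}d$-large, $\dim U_u=uc$ whenever $a_0-uc\geq\sigma$.
For $1\leq t\leq q$ and general $p_1,\ldots,p_q\in L$, put
\[
\kappa(u,t)=\dim\Big(Y_t(p_t)\cap\big(U_u+Y_1(p_1)+\cdots+Y_{t-1}(p_{t-1})\big)\Big).
\]
Because the $g_i$ are general, the same number results from any $t$ distinct indices, in any order.
The function $\kappa$ is nondecreasing in both arguments, and its values lie between $0$ and $y$.

\smallskip
\noindent{\em Claim.} If $\kappa(u-1,t-1)=\kappa(u,t)>0$ and $D=a_0-uc\geq3b\sigma$, then $U_u+\sum_{i\leq t}Y_i(p_i)=T$.

\smallskip
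\noindent{\em Proof of the Claim.} Write $\kappa=\kappa(u,t)$. For $i\leq t$, put
\[
K_i=Y_i(p_i)\cap\Big(U_u+\sum_{l\leq t,\ l\neq i}Y_l(p_l)\Big).
\]
This space is unchanged if we omit any one of the $u$ translates together with any one $Y_l$, $l\neq i$.
By Remark \ref{stationary}, $K_i=K_i(p_i)$ depends only on $p_i$, the $g$'s being fixed. Put
\[
\Omega=U_u+\sum_{i\leq t}K_i(p_i),\qquad\text{so that}\quad\dim\Omega\leq uc+t\kappa.
\]
For general $p\in L$, an element of $K_i(p)$ is the sum of an element of $U_u$ and of elements $v_l\in Y_l(p_l)$, $l\neq i$.
The definition of $K_l$, applied with $p_i$ replaced by $p$, shows that $v_l\in K_l(p_l)$. Hence $K_i(p)\subseteq\Omega$.

Regard $K_i(p)$ as a subspace of $W_{g_ipB}/W_{g_iB_0}$, and take a limit as $p$ tends to $\tau_a$ along a curve.
Using \eqref{inj}, we obtain a $\kappa$-dimensional subspace $K_{i,a}\subseteq Y_i(\tau_a)$.
It lies in $\Omega$, and it does not depend on the $u$ translates.

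Put $E_i=\sum_aK_{i,a}$. By Lemma \ref{blocks}(b), the $b$ subspaces $K_{i,a}$ of $E_i$ have zero intersection.
So $b(\dim E_i-\kappa)\geq\dim E_i$. By \eqref{inj}, the sum $E=\sum_{i\leq t}E_i$ is direct. Therefore
\[
E\subseteq\Omega,\qquad\dim E\geq\frac{b}{b-1}\,t\kappa.
\]
The annihilator in $A_0$ of any subspace $E'\subseteq E$ contains $A\cap I(\bigcup_ig_iX)$. So $(R_{j+1})$ applies to this annihilator and the $u$ translates.

If $\dim E\geq D+\sigma$, it gives $U_u+E=T$. Then $\Omega=T$, and the Claim follows. Otherwise
\[
t\kappa<\frac{b-1}{b}(D+\sigma)\leq D-\sigma-1.
\]
Choose $E'\subseteq E$ of dimension $t\kappa+1$. Then $(R_{j+1})$ gives $\dim(U_u+E')=uc+t\kappa+1$, which exceeds $\dim\Omega$.
This is impossible. \hfill$\Box$

\smallskip
Put $t_0=q-y-1$, which is positive for large $d$. For an integer $u_0\geq0$, consider the chain of $y+2$ pairs
\[
(u_0+i,\ t_0+i),\qquad0\leq i\leq y+1.
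\]
The function $\kappa$ must take the same value at two consecutive pairs. We use two choices of $u_0$.
Both are positive for large $d$, since $a_0\geq\frac12\dim A$ while $qy+yc=o(d^n)$.

First take $u_0$ to be the largest integer with $(u_0+y+1)c+qy<a_0$.
Every pair $(u,t)$ in the chain then has $uc+ty<a_0$, and $a_0-uc\geq3b\sigma$ by \eqref{capacity}.
The conclusion of the Claim is impossible for reasons of dimension, so the repeated value is $0$. Hence $\kappa(u_0,t_0)=0$.
It follows that $u_0$ general translates of $Z$, together with the blocks $g_ip_iB$ for $i\leq t_0$, are independent on $A$.
By Remark \ref{semicont}, so are $s^-=u_0+t_0k$ general translates. Here
\[
s^-c\geq\dim A-(y+2)c-(y+1)kc.
\]

Next take $u_0$ to be the least integer with $u_0c+t_0y>a_0$. Every pair in the chain now has $uc+ty>a_0$.
By \eqref{capacity}, it also has
\[
a_0-uc\geq t_0y-(y+2)c=qy-O(d^{r+j})\geq3b\sigma.
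\]
Thus $\dim U_u=uc$, and $\kappa(u,t)>0$ for reasons of dimension. By the Claim, $u_0+y+1$ general translates together with the $q$ blocks $g_ip_iB$ kill $A$.
Hence so do $s^+=u_0+y+1+qk$ general translates. Here
\[
s^+c\leq\dim A+(y+1)y+(y+2)c.
\]

Both error terms are $O(d^{r+j})$. Independence for $s^-$ implies it for all smaller $s$, and killing $A$ for $s^+$ implies it for all larger $s$.
This proves $(R_j)$.
\end{proof}

\section{Removing the error term}

\subsection{Two blocks that differ by one condition}
We need a configuration that fails to have maximal rank by exactly one condition, in exactly one degree.
It comes from flats that all meet a line.

\begin{lemma}\label{line}
Let $z\geq2$.
\begin{enumerate}
\item[(a)] Any $k$ disjoint flats of multiplicity $z$ are independent on $S_d$ for $d\geq kz-1$.
\item[(b)] Let $k$ be large, and let the $k$ flats be general among those meeting a line $\ell$.
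Then the rank of the $k$ flats of multiplicity $z$ on $S_{kz-2}$ is at least $kc_z(kz-2)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_1,\ldots,Q_k$ be the ideals of the flats, and put $\Pi=Q_2^z\cdots Q_k^z$.
Consider a relation $\lambda_1+\cdots+\lambda_k=0$, in which $\lambda_i\in S_d^*$ annihilates $(Q_i^z)_d$.
Then $\lambda_1$ annihilates $(Q_1^z+\Pi)_d$.

Modulo $Q_1$, every other $Q_i$ is the irrelevant ideal. Hence
\begin{equation}\label{filt}
(Q_1^a)_d\subseteq Q_1^{a+1}+\Pi\qquad\text{whenever }d\geq a+(k-1)z.
\end{equation}
If $d\geq kz-1$, this applies for all $a\leq z-1$, so $\lambda_1=0$. The same holds for each $\lambda_i$, which proves (a).

Now let $d=kz-2$. By (a) applied to $k-1$ flats, a relation is determined by $\lambda_1$.
So it suffices to show that $R=(S/(Q_1^z+\Pi))_d$ has dimension at most $1$.

Choose coordinates $u_0,\ldots,u_r,v_0,\ldots,v_{h-1}$ with $Q_1=(v)$, such that $\ell$ is defined by the variables other than $u_0$ and $v_0$.
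By \eqref{filt}, $R$ is spanned by the monomials of bidegree $((k-1)z-1,\,z-1)$ in $(u,v)$.

For $i\geq2$, the $i$-th flat lies in a linear space $u=A_iv$, where $A_i$ is an $(r+1)\times h$ matrix.
The condition of meeting $\ell$ says that the first column of $A_i$ vanishes below its top entry.
We may take the $A_i$ general in the vector space $\mathcal M$ of such matrices. For $i\neq l$, the quadric
\[
(u-A_iv)_a(u-A_lv)_b-(u-A_iv)_b(u-A_lv)_a\ \in\ Q_iQ_l
\]
is congruent modulo $Q_1^2$ to the bilinear form
\[
\omega=u_a(Bv)_b-u_b(Bv)_a,\qquad B=A_i-A_l.
\]
Any form in $u$ of degree $(k-1)z-2$ is congruent modulo $Q_1$ to an element of the product of the remaining factors of $\Pi$.
Multiplying by this element and by a form of degree $z-2$ in $v$, we see that every multiple of $\omega$ of the above bidegree is zero in $R$.

For large $k$ the differences $A_i-A_l$ span $\mathcal M$, so the same is true for every $B\in\mathcal M$.
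Taking $B$ with a single nonzero entry in the top row gives the forms $u_av_e$ with $a\neq0$.
Taking $B$ with a single nonzero entry in the second row gives the forms $u_0v_e$ with $e\neq0$.
Thus $R$ is spanned by one monomial in $u_0$ and $v_0$.
\end{proof}

\begin{proposition}\label{adjacent}
For some $k$, there are $k$-blocks $B^1$ and $B^2$ of $Z$ such that $\dim(W_{B^1}+W_{B^2})=kc+1$ for all large $d$.
\end{proposition}

\begin{proof}
A block of a block of $Z$ is a block of $Z$. So we may replace $Z$ by the reverse lexicographic generic initial scheme of two disjoint translates.
Then $I(Z)$ is strongly stable, its generators do not involve $x_n$, and $\deg Z\geq2$.

Let $z$ be least with $x_{h-1}^z\in I(Z)$. Then $(x_0,\ldots,x_{h-1})^z\subseteq I(Z)$, so $Z$ lies in a flat of multiplicity $z$, and $z\geq2$.
The coordinate line $\ell$ with coordinates $x_{h-1},x_n$ meets $Z$ in a scheme of length $z$.

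Take $k_1$ large and put $t=k_1z-2$. Let $Y'$ be the union of $k_1$ general translates of $Z$ under the stabilizer of $\ell$.
Their supports are disjoint, and are general among flats meeting $\ell$.
Since $Y'\cap\ell$ has length $t+2$, the translates are not independent on $S_t$. By Lemma \ref{line},
\[
H_{Y'}(t-1)\geq(k_1-1)P_Z(t-1),\quad H_{Y'}(t)=k_1P_Z(t)-1,\quad H_{Y'}(t+1)=k_1P_Z(t+1).
\]
Apply Lemma \ref{large} in degree $\lfloor\eta_0(t-1)\rfloor$. Its hypothesis holds because $k_1=O(t)$ and $2r<n$.
It shows that $I(Y')_d$ is $\eta_0d$-large for $d=t-1,t,t+1$.

The error term in $(R_0)$ corresponds to a bounded number of translates.
On the other hand, the first differences of the rational function $N_d/P_Z(d)$ tend to infinity, because $h\geq2$.
So for any constant $C'$, once $k_1$ is large, we can choose an integer $k\geq k_1$ with
\[
\frac{N_{t-1}}{P_Z(t-1)}+C'\leq k\leq\frac{N_t}{P_Z(t)}-C'.
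\]
Take $C'$ large, and let $Y_0$ be the union of $Y'$ and $k-k_1$ general translates. By $(R_0)$, applied to the three spaces $I(Y')_d$,
\[
I(Y_0)_{t-1}=0,\qquad H_{Y_0}(t)=kP_Z(t)-1,\qquad H_{Y_0}(t+1)=kP_Z(t+1).
\]
For large $t$ it follows that $\cI_{Y_0}$ is $(t+2)$-regular. Thus $H_{Y_0}(d)=kP_Z(d)$ for all $d>t$.

Deform $Y_0$ in a one-parameter family $Y_\tau$ to a general union of $k$ translates. By $(R_0)$ for $S_t$, we have $H_{Y_\tau}(t)=kP_Z(t)$.
Write $I_0$ and $I_\tau$ for the ideals, and let $\bar I\subseteq I_0$ be the degreewise limit of $I_\tau$.
By semicontinuity, $\bar I$ agrees with $I_0$ in every degree except $t$, where it has codimension $1$.

Choose coordinates so that $x_n$ is a nonzerodivisor modulo $I_0$ and modulo the general $I_\tau$.
Write $\flat$ for the image of an ideal in $S/(x_n)=\Bbbk[x_0,\ldots,x_{n-1}]$. Put
\[
J^1=I_0^\flat,\qquad J^2=\lim_{\tau\to0}I_\tau^\flat.
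\]
The extensions $I_0^\flat S$ and $I_\tau^\flat S$ are initial ideals of $I_0$ and $I_\tau$ for the weight $(1,\ldots,1,0)$.
So $J^1S$ and $J^2S$ define $k$-blocks $B^1$ and $B^2$.

Both $J^1$ and $J^2$ contain $\bar I^\flat$. Since $\bar I\cap x_nS\subseteq x_nI_0$, we have
\[
\dim\bar I^\flat_i\geq\dim\bar I_i-\dim(I_0)_{i-1}=
\begin{cases}\dim J^2_i&\text{if }i\neq t+1,\\ \dim J^2_i-1&\text{if }i=t+1.\end{cases}
\]
Also $\dim J^1_t=\dim J^2_t+1$. For large $d$, the spaces $(J^aS)_d=\bigoplus_{i\leq d}x_n^{d-i}J^a_i$, $a=1,2$, both have codimension $kc$ in $S_d$.
We have shown that they are distinct and that their intersection has codimension at most $1$ in each. This is the assertion.
\end{proof}

\subsection{Exact maximal rank}
We use the defect form of Rado's theorem \cite{Ra,Pe}. Let $F_1,\ldots,F_q$ be nonempty finite sets of vectors.
Then the largest dimension spanned by a choice of one vector from each $F_i$ is
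\[
\min_{J\subseteq\{1,\ldots,q\}}\Big(\dim\operatorname{span}\bigcup_{i\in J}F_i+q-|J|\Big).
\]

\begin{theorem}\label{exact}
Put $\eta=\eta_0/2$, which depends only on $n$ and $r$. Let $Z$ have dimension $r$ and let $d$ be large.
For every $\eta d$-large $A\subseteq S_d$ and every $s\geq0$, the rank of $s$ general translates of $Z$ on $A$ is $\min\{sc,\dim A\}$.
\end{theorem}

\begin{proof}
Let $\sigma=\lceil Cd^r\rceil$ be the error term in $(R_0)$. We may assume $|sc-\dim A|<\sigma$.
Take $B^1,B^2$ as in Proposition \ref{adjacent}. Put $X=B^1\cup B^2$ and $q=5\sigma+2$, and choose general $g_1,\ldots,g_q\in G$.
Since $q=O(d^r)$, Lemma \ref{large} and $(R_r)$ show that $A\cap I(\bigcup_ig_iX)$ is $\eta_0d$-large and that the $g_iX$ are independent on $A$.

Let $A_0\subseteq A$ be the annihilator of the spaces $W_{g_iB^1}\cap W_{g_iB^2}$. Then $\dim A_0=\dim A-q(kc-1)$.
Each $g_iB^a$ imposes just one further condition $v_i^a\in A_0^*$, and the $2q$ vectors $v_i^a$ are linearly independent.

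Let $U\subseteq A_0^*$ be spanned by the conditions imposed by $u=s-qk$ further general translates.
The number $u$ is positive, because $s$ has order $d^h$. Put
\[
D=\dim A_0-uc=\dim A-sc+q\geq4\sigma+2.
\]
By $(R_0)$, $\dim U=uc$. So $A_0^*/U$ has dimension $D$.

For $J\subseteq\{1,\ldots,q\}$, let $\rho(J)$ be the dimension spanned in $A_0^*/U$ by the vectors $v_i^1,v_i^2$ with $i\in J$.
The annihilator of these vectors in $A_0$ is $\eta_0d$-large. Applying $(R_0)$ to it gives
\[
\rho(J)=2|J|\ \text{ if }2|J|\leq D-\sigma,\qquad\rho(J)=D\ \text{ if }2|J|\geq D+\sigma.
\]
In the remaining range, passing to a subset of $J$ gives
\[
\rho(J)\geq D-\sigma-1\geq(D+\sigma)/2>|J|.
\]
Thus $\rho(J)\geq\min\{|J|,D\}$ for every $J$.

By Rado's theorem, we can choose $a_i\in\{1,2\}$ so that the vectors $v_i^{a_i}$ span a subspace of $A_0^*/U$ of dimension $\min\{q,D\}$.
The blocks $g_iB^{a_i}$ together with the $u$ translates then have rank
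\[
q(kc-1)+uc+\min\{q,D\}=\min\{sc,\dim A\}
\]
on $A$. Now apply Remark \ref{semicont}.
\end{proof}

\subsection{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a large $d$. By adding or discarding translates, we reduce to the case
\[
N_d/2\leq\sum_is_iP_{Z_i}(d)\leq2N_d.
\]
Then $\sum_is_i$ has order $d^h$. Fix a large constant $L>2\nu$, and put $s=\lceil\sum_is_i/L\rceil$.
Write $s_i=a_is+b_i$ with $0\leq b_i<s$. The integers $a_i$ are at most $L$ and are not all zero.

Let $Z'$ be a disjoint union of one translate of each $Z_i$. If $L$ is large enough, independently of $d$,
then $s$ general translates of $Z'$ are independent on $S_d$ by $(R_r)$. By Lemma \ref{large}, they also cut out an $\eta d$-large subspace.
Keep only $b_i$ of the copies of $Z_i$ among them. These are independent and cut out an $\eta d$-large space $A$.

Let $Z$ be a disjoint union of $a_i$ translates of $Z_i$, $1\leq i\leq\nu$. We fix one such scheme for each of the finitely many possible tuples $(a_i)$.
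By Theorem \ref{exact}, $s$ general translates of $Z$ have rank $\min\{sP_Z(d),\dim A\}$ on $A$.
This produces one configuration with the asserted Hilbert function in degree $d$. By semicontinuity, the general configuration has it too.

Enlarge $d_0$ so that $h^0(\cO_{Z_i}(d))=P_{Z_i}(d)$ for $d\geq d_0$, and so that $\cO_{Z_i}(d)$ has no higher cohomology for $d\geq d_0-n$.
If $S_d\to H^0(\cO_X(d))$ is surjective for one $d\geq d_0$, then $\cI_X$ is $(d+1)$-regular, and the map is surjective in all higher degrees.
So only finitely many degrees matter, and one open set of configurations works for all $d\geq d_0$.

Finally, a general translate imposes at least one condition on any nonzero space of forms.
If $\sum_is_i\geq N_{d_0}$, then $I(X)_d=0$ for all $d\leq d_0$, so $X$ has maximal rank.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fatCor}]
Apply Theorem \ref{main} to flats of multiplicities $1,\ldots,m$, and take $s_0=N_{d_0}$.
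For $m-1\leq d<d_0$, both sides of the formula are zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{containCor}]
For fixed $m$, Corollary \ref{fatCor} gives
\begin{equation}\label{alpha}
\alpha(I^{(m)})\sim\Big(m(m+1)\cdots(m+h-1)\binom nr s\Big)^{1/h}\qquad\text{as }s\to\infty.
\end{equation}
Hence $\alpha(I^{(m)})/\alpha(I)$ tends to $\binom{m+h-1}{h}^{1/h}$.
If this limit is less than $q$, then $\alpha(I^{(m)})<\alpha(I^q)$ for large $s$, and containment fails.

Suppose the limit exceeds $q$. Then $m>q$, and for large $s$ we have $\alpha(I^{(m)})\geq qa$, where $a=\alpha(I)+1$.
So it suffices to show that $(I^{(q)})_d=(I^q)_d$ for $d\geq qa$.

By maximal rank, the sheaf $\cI$ of $I$ is $a$-regular. It therefore has a resolution $F_\bullet$ in which $F_i$ is a sum of copies of $\cO(-a-i)$,
with $F_0=I_a\otimes\cO(-a)$. Assume inductively that $\cI^{q-1}$ is $(q-1)a$-regular, and consider the complex
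\[
F_\bullet\otimes\cI^{q-1}\longrightarrow\cI^q\longrightarrow0.
\]
It is exact at $\cI^q$ and away from the flats. Since the flats are disjoint, its homology sheaves are direct sums of translates of fixed sheaves that do not depend on $s$.
For large $s$, their twists in degrees at least $qa-n$ thus have no higher cohomology.
A chase through the complex shows that $\cI^q$ is $qa$-regular, and that
\[
H^0(\cI^q(d))=I_a\cdot H^0(\cI^{q-1}(d-a))\qquad\text{for }d\geq qa.
\]
As $(I^{(q)})_d=H^0(\cI^q(d))$, the required equality follows by induction on $q$.

For the last assertion, use the containments $I^{(t(m+h-1))}\subseteq(I^{(m)})^t$ of \cite{ELS}. They give the first of the inequalities
\[
\frac{\alpha(I^{(m)})}{m+h-1}\leq\gamma(I)\leq\frac{\alpha(I^{(m)})}{m},
\]
and the second follows from $(I^{(m)})^t\subseteq I^{(mt)}$. Choose $m$ large in terms of $\epsilon$, and apply \eqref{alpha}.
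\end{proof}

\begin{thebibliography}{BDSSS}

\bibitem[\AA d]{Ad} B. \AA dlandsvik, \emph{Joins and higher secant varieties}, Math. Scand. 61 (1987), 213--222.

\bibitem[Al]{Al} T. Aladpoosh, \emph{Postulation of generic lines and one double line in $\pr^n$ in view of generic lines and one multiple linear space}, Selecta Math. 25 (2019).

\bibitem[AH]{AH} J. Alexander and A. Hirschowitz, \emph{An asymptotic vanishing theorem for generic unions of multiple points}, Invent. Math. 140 (2000), 303--325.

\bibitem[BDSSS]{BDSSS} T. Bauer, S. Di Rocco, D. Schmitz, T. Szemberg and J. Szpond, \emph{On the postulation of lines and a fat line}, J. Symbolic Comput. 91 (2019), 3--16.

\bibitem[BC]{BC} A. Taveira Blomenhofer and A. Casarotti, \emph{Nondefectivity of invariant secant varieties}, preprint, 2023.

\bibitem[BH]{BH} C. Bocci and B. Harbourne, \emph{Comparing powers and symbolic powers of ideals}, J. Algebraic Geom. 19 (2010), 399--417.

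\bibitem[CCG]{CCG} E. Carlini, M. V. Catalisano and A. V. Geramita, \emph{Bipolynomial Hilbert functions}, J. Algebra 324 (2010), 758--781.

\bibitem[DHST]{DHST} M. Dumnicki, B. Harbourne, T. Szemberg and H. Tutaj-Gasi\'nska, \emph{Linear subspaces, symbolic powers and Nagata type conjectures}, Adv. Math. 252 (2014), 471--491.

\bibitem[ELS]{ELS} L. Ein, R. Lazarsfeld and K. Smith, \emph{Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. 144 (2001), 241--252.

\bibitem[Gr1]{Gr1} M. Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. 1389, Springer, 1989, 76--86.

\bibitem[Gr2]{Gr2} M. Green, \emph{Generic initial ideals}, in Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 119--186.

\bibitem[GHV1]{GHV1} E. Guardo, B. Harbourne and A. Van Tuyl, \emph{Symbolic powers versus regular powers of ideals of general points in $\pr^1\times\pr^1$}, Canad. J. Math. 65 (2013), 823--842.

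\bibitem[GHV2]{GHV2} E. Guardo, B. Harbourne and A. Van Tuyl, \emph{Asymptotic resurgences for ideals of positive dimensional subschemes of projective space}, Adv. Math. 246 (2013), 114--127.

\bibitem[HH]{HH} R. Hartshorne and A. Hirschowitz, \emph{Droites en position g\'en\'erale dans l'espace projectif}, Lecture Notes in Math. 961, Springer, 1982, 169--188.

\bibitem[Ne]{Ne} G. Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris 355 (2017), 272--276.

\bibitem[OAI]{OAI} OpenAI, \emph{Nagata's conjecture for plane curves}; \emph{Maximal Seshadri constants on arbitrary polarized surfaces}; \emph{Maximal multipoint Seshadri constants in higher dimensions}, preprints, 2026, github.com/openai/math.

\bibitem[Pe]{Pe} H. Perfect, \emph{A generalization of Rado's theorem on independent transversals}, Proc. Cambridge Philos. Soc. 66 (1969), 513--515.

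\bibitem[Ra]{Ra} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. 13 (1942), 83--89.

\bibitem[RRS]{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, \emph{A Dirac-type theorem for 3-uniform hypergraphs}, Combin. Probab. Comput. 15 (2006), 229--251.

\end{thebibliography}

\end{document}
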